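\documentclass{amsart}
\usepackage{amssymb}

\title{Linking with invariant measures and Katok's question in Hofer's metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Lk}{\operatorname{Lk}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\begin{abstract}
For area-preserving diffeomorphisms of the $2$-sphere, we show that any two invariant measures imply the existence of periodic orbits whose linking numbers with them account for the difference of their mean actions. We deduce that a Hamiltonian diffeomorphism of the sphere, or a compactly supported one of the disc, has zero topological entropy if and only if it is a limit of integrable diffeomorphisms in Hofer's metric. This answers a question of Katok for these surfaces and this topology.
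\end{abstract}

\maketitle

\section{Introduction}

Let $\varphi$ be a smooth area-preserving diffeomorphism of a surface. We call $\varphi$ \emph{integrable} if it preserves a Morse function. Its ergodic measures then live on graphs, so its topological entropy is zero. This article is about the converse, which was proposed by Katok (see \cite{BH, Bramham}):

\begin{quote}
\textbf{Question:} In low dimensions, is every conservative system with zero topological entropy a limit of integrable systems?
\end{quote}

\noindent The question makes sense in several topologies. In the $C^0$ topology, Bramham \cite{Bramham} showed that irrational pseudo-rotations of the disc are limits of periodic diffeomorphisms, which need not preserve the given area form. Le Calvez \cite{LeCalvez} later found another proof. Brandenbursky and Khanevsky \cite{BK} showed that, in this topology, ``integrable'' cannot be replaced by ``autonomous''. For general maps of the sphere with zero entropy there are the structure theorems of Franks--Handel \cite{FH} and Le Calvez--Tal \cite{LT}, but we know of no approximation theorem which applies to all of them.

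In Hofer's metric, Alves and Meiwes \cite{AM} proved that topological entropy is lower semicontinuous; see also \cite{Hutchings-braid}, and \cite{AMS} for recent related work. Zero entropy is therefore necessary for approximation by integrable maps. We prove that on the sphere and the disc it is also sufficient.

\subsection{Integrable approximation}

Let $S^1=\R/\Z$ and $Y=S^1\times S^2$. Write $\varphi_H$ for the time-one map of a Hamiltonian $H\in C^\infty(Y)$. Every diffeomorphism of $S^2$ which preserves the area form is of this kind.

\begin{theorem}\label{thm-main}
Suppose $h_{\rm top}(\varphi_H)=0$. For every $\epsilon>0$ there is $H'\in C^\infty(Y)$ such that $\max|H-H'|<\epsilon$ and $\varphi_{H'}$ is integrable. The same holds for compactly supported Hamiltonians on the open disc.
\end{theorem}

There is no non-degeneracy hypothesis, and no hypothesis on the number of periodic points.

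\begin{corollary}
In $\mathrm{Ham}(S^2)$ and in $\mathrm{Ham}_c(D^2)$, the closure of the set of integrable maps in Hofer's metric is exactly the set of maps with zero topological entropy.
\end{corollary}

\begin{proof}
The Hofer distance from $\varphi_H$ to $\varphi_{H'}$ is at most $2\max|H-H'|$, so one inclusion is Theorem \ref{thm-main}. The other is the lower semicontinuity of $h_{\rm top}$ \cite{AM, Hutchings-braid}, where we view the disc as a punctured sphere.
\end{proof}

\subsection{An implied existence result for invariant measures}

Let $R=\partial_t+X_H$ be the suspended vector field on $Y$, and let $\M$ be the set of its invariant probability measures. A simple closed orbit $\gamma$ of $R$ has an average linking number $\Lk(\gamma,\mu)$ with each $\mu\in\M$. In this average the linking of $\gamma$ with itself is measured by its rotation number (Definition \ref{def-link}). The main step towards Theorem \ref{thm-main} is the following statement, which holds whatever the entropy.

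\begin{theorem}\label{thm-implied}
For all $\mu_1,\mu_2\in\M$ and $\epsilon>0$ there is a simple closed orbit $\gamma$ with
\[
 \Lk(\gamma,\mu_1)-\Lk(\gamma,\mu_2)<\int H\,d\mu_1-\int H\,d\mu_2+\epsilon .
\]
\end{theorem}

\begin{example}
With the conventions below, $H=\theta x_3/2$ generates the rotation by $\theta$ turns. Let $\mu_1,\mu_2$ be carried by the north and south poles. Each pole has linking number $0$ with the other, and their rotation numbers are $\theta$ and $-\theta$. Taking either pole as $\gamma$, the left side equals $\theta=\int H\,d\mu_1-\int H\,d\mu_2$.
\end{example}

\subsection{Comments, sources, and outline}

\subsubsection{Comments}
Theorem \ref{thm-main} gives uniform convergence of Hamiltonians. It does not give $C^0$ convergence of the maps, and we leave Katok's question open in the $C^0$ and $C^\infty$ topologies. We do not treat surfaces of positive genus.

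\subsubsection{Sources}
The term ``implied existence'' comes from Momin's work \cite{Momin}, with which our argument has some parallels. He extends a known link of closed orbits to cylinders across a cobordism, and uses positivity of intersections to control linking with it. For elliptic orbits this requires the link to rotate at least as fast at the top of the cobordism as at the bottom. He then replaces the flow on the complement of the link by a model.

We work with an invariant measure in place of the link. Its trajectories are thickened to tubes, and positivity of intersections is obtained by making the tubes spin faster than the flow does. Spectral invariants of periodic Floer homology take the place of contact homology.

Several other ingredients are borrowed. Action was interpreted as average linking by Fathi and by Gambaudo--Ghys \cite{GG}. The closest relatives of Theorem \ref{thm-implied} that we know are Hutchings' mean action inequality \cite{Hutchings-mean}, and the action--linking relation proved in \cite{BHS} for Reeb flows with equidistributed closed orbits. Differentiating a Weyl law along a path is an idea of Irie \cite{Irie}. Section \ref{sec-inflation} combines symplectic inflation \cite{LM} with the ergodic averaging that Polterovich \cite{Polterovich} used in Hofer geometry.

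\subsubsection{Outline}
Section \ref{sec-setup} fixes notation and recalls the spectral invariants. Section \ref{sec-int} constructs the tubes and proves their monotonicity property. Theorem \ref{thm-implied} is proved in Section \ref{sec-implied}. In Section \ref{sec-inflation} we use it to move almost all of the area onto a link, and in Section \ref{sec-models} we insert an integrable model on the complement.

\section{Review of the set-up}\label{sec-setup}

\subsection{Admissible forms}

Let $S^2\subset\R^3$ be the unit sphere and $\omega$ its round area form, scaled to have total area $1$. We orient $Y$ by $dt\wedge\omega$ and call the spheres $\{t\}\times S^2$ \emph{fibers}. A one-form $\beta$ on $Y$ is \emph{admissible} if $\omega_\beta=\omega+d\beta$ is positive on the fibers. The kernel of $\omega_\beta$ is then spanned by a vector field $R_\beta$ with $dt(R_\beta)=1$. With the convention $\omega(X_H,\cdot)=dH_t$ we have $R_{H\,dt}=\partial_t+X_H$.

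We say that the two-form $\rho\,\iota_V(dt\wedge\omega)$, where $\rho\ge0$ and $dt(V)=1$, has \emph{density} $\rho$ and \emph{velocity} $V$. When such forms are added, the densities add and the velocities are averaged with the densities as weights. The form $\omega_{H\,dt}$ has density $1$ and velocity $R$.

The \emph{degree} of a loop $\gamma$ in $Y$ is $\int_\gamma dt$. If $D$ is a $2$-chain in $S^2$ bounded by the projection of $\gamma$, we put
\[
 \A_\beta(\gamma)=\int_D\omega+\int_\gamma\beta\in\R/\Z,\qquad
 E(\beta)=\int_Y\beta\wedge\left(\omega+\tfrac12 d\beta\right).
\]

\begin{lemma}\label{lem-moser}
Let $\beta_u$, $u\in[0,1]$, be a piecewise smooth path of admissible forms with $\beta_0=H_0\,dt$. There are functions $H_u$, and diffeomorphisms $\Phi_u$ of $Y$ preserving each fiber, such that $\Phi_0=\mathrm{id}$ and
\[
 \Phi_u^*\omega_{\beta_u}=\omega_{H_u dt},\qquad \partial_uH_u=\dot\beta_u(R_{\beta_u})\circ\Phi_u .
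\]
In particular $\varphi_{H_u}$ is conjugate to the return map of $R_{\beta_u}$. Moreover $E(H_u\,dt)=E(\beta_u)$, and $\A_{H_udt}(\gamma)=\A_{\beta_u}(\Phi_u\gamma)$ for all loops $\gamma$.
\end{lemma}

\begin{proof}
There is a unique vector field $Z_u$ tangent to the fibers such that $\dot\beta_u+\iota_{Z_u}\omega_{\beta_u}$ vanishes on the fibers. This form is then $f_u\,dt$ with $f_u=\dot\beta_u(R_{\beta_u})$. Let $\Phi_u$ be the flow of $Z_u$, and define $H_u$ by the stated formula. The $u$-derivatives of $\Phi_u^*\omega_{\beta_u}$, $E(\beta_u)$ and $\A_{\beta_u}(\Phi_u\gamma)$ are
\[
 \Phi_u^*d(f_u\,dt),\qquad \int_Y f_u\,dt\wedge\omega_{\beta_u},\qquad \int_{\Phi_u\gamma}f_u\,dt .
\]
Integrating gives the three identities in turn.
\end{proof}

\subsection{Spectral invariants}

The next theorem is all that we use from Floer theory. Items (1) and (2) are in \cite{CHS}, and the Weyl law (3) was proved in \cite{CPZ} and \cite{EH}. We have normalized the invariants by subtracting their values at $H=0$, which are integers.

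\begin{theorem}\label{thm-pfh}
There are maps $c_k:C^\infty(Y)\to\R$, $k\ge1$, such that
\begin{enumerate}
 \item $|c_k(H)-c_k(H')|\le k\max|H-H'|$;
 \item modulo $\Z$, $c_k(H)$ is the sum of the actions $\A_{H\,dt}$ of finitely many closed orbits of $R_{H\,dt}$ whose degrees add up to $k$ (repetitions are allowed);
 \item $c_k(H)/k\to\int_YH\,dt\wedge\omega$ as $k\to\infty$.
\end{enumerate}
\end{theorem}

For admissible $\beta$, let $H^\beta$ be the final Hamiltonian given by Lemma \ref{lem-moser} for the path $u\beta$. It depends smoothly on $\beta$. Put $c_k(\beta)=c_k(H^\beta)$. Then
\begin{equation}\label{eq-weyl}
 \lim_{k\to\infty}c_k(\beta)/k=E(\beta).
\end{equation}

\begin{lemma}\label{lem-meanvalue}
Let $\beta_u$, $u\in[0,1]$, be a smooth path of admissible forms. Suppose $\int_\gamma\dot\beta_u\ge\kappa\deg\gamma$ for every $u$ and every closed orbit $\gamma$ of $R_{\beta_u}$ of degree at most $k$. Then $c_k(\beta_1)-c_k(\beta_0)\ge\kappa k$.
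\end{lemma}

\begin{proof}
Put $H_u=H^{\beta_u}$, and differentiate in $u$ the identity between the actions of $H_u\,dt$ and of $\beta_u$. Since closed orbits are critical points of the action, we find that the path $H_u\,dt$ satisfies the same hypothesis. After $\kappa$ is lowered slightly, the hypothesis survives small perturbations of the path, because the closed orbits of degree at most $k$ form a compact set. By Theorem \ref{thm-pfh}(1) we may therefore assume that $H_u(t,x)$ is real analytic in all variables.

The pairs consisting of a parameter $u$ and a list of periodic points of total period $k$ now form a compact real analytic set. Along an arc in this set, the differential of the total action is $\big(\sum_i\int_{\gamma_i}\partial_uH_u\,dt\big)du$. So the total action takes finitely many values for each $u$. The set of these values is subanalytic in $[0,1]\times\R/\Z$. Away from finitely many $u$ it is therefore a finite union of graphs, each of which lifts to such an arc. These graphs have slope at least $\kappa k$, and the continuous function $u\mapsto c_k(H_u)$ runs along them.
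\end{proof}

\section{Intersections and monotonicity}\label{sec-int}

From now on $H$ is fixed, $X=X_H$, and $R=\partial_t+X$. A measure $\mu\in\M$ disintegrates as $dt\otimes\mu_t$, where the $\mu_t$ are probability measures on $S^2$ transported by $X$.

\subsection{Linking numbers}

Let $y=y(t)$ be a trajectory of $X$. On $\R\times S^2$, with coordinates $(t,x)$, put
\begin{gather*}
 a_y=\tfrac14|x-y|^2,\qquad W_y=(y\times\dot y)\times x,\qquad \zeta_y=2\pi\,y\times x,\\
 \alpha_y=\frac{\langle y\times x,\,dx-W_y\,dt\rangle}{2\pi|y\times x|^2},\qquad
 \lambda_y=\frac{\langle y\times x,\,dx-\dot y\,dt\rangle}{2\pi|x-y|^2}.
\end{gather*}
The field $W_y$ is an infinitesimal rotation which moves $y$ with velocity $\dot y$. Its Hamiltonian is $h_y=\langle x,y\times\dot y\rangle/4\pi$. In the frame carried by $W_y$ the point $y$ is at rest, $a_y$ is the area of the cap about $y$ bounded by the circle through $x$, and $\alpha_y$ is the differential of the longitude, measured in turns. Thus $\alpha_y$ is closed, $\alpha_y(\zeta_y)=1$, and $da_y\wedge\alpha_y=\omega+dh_y\wedge dt$. Using $|y\times x|^2=4a_y(1-a_y)$ one computes
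\begin{equation}\label{eq-lambda}
 \lambda_y=(1-a_y)\alpha_y+h_y\,dt,\qquad\text{hence}\qquad d\lambda_y=-\omega .
\end{equation}
The form
\begin{equation}\label{eq-eta}
 \eta_y=a_y\alpha_y=\frac{\langle y\times x,\,dx-W_y\,dt\rangle}{8\pi(1-a_y)}
\end{equation}
is smooth across $x=y$ and vanishes there. So the same is true of $\lambda_y-\alpha_y$. Finally
\[
 \lambda_y(R)=\ell_t(x,y):=\frac{\langle y\times x,\,X_t(x)-X_t(y)\rangle}{2\pi|x-y|^2}
\]
is bounded, and symmetric in $x$ and $y$.

Let $\gamma$ be a simple closed orbit of degree $p$, and let $\gamma_t$ be its intersection with the fiber at time $t$. Define $\lambda_\gamma=\frac1p\sum_{y\in\gamma_t}\lambda_y$ on $Y\setminus\gamma$. Near $\gamma$ we write $a,\alpha,\zeta$ for the objects attached to the nearest strand. Blow up $Y$ along $\gamma$, replacing $\gamma$ by its torus of normal directions. Then $R$, $\alpha$, $\zeta$ and $\lambda_\gamma$ extend smoothly to this boundary torus. By Poincar\'e's theorem, the time averages of $\alpha(R)$ converge uniformly on the torus to a constant $\theta_\gamma$, the \emph{rotation number} of $\gamma$.

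\begin{definition}\label{def-link}
For $\mu\in\M$, let $\Lk(\gamma,\mu)$ be the integral of $\lambda_\gamma(R)$ against any invariant lift of $\mu$ to the blow-up. Explicitly,
\begin{equation}\label{eq-link}
 \Lk(\gamma,\mu)=\int_{S^1}\frac1p\sum_{x\in\gamma_t}\int_{y\ne x}\ell_t(x,y)\,d\mu_t(y)\,dt+\frac{\mu(\gamma)}{p}\,\theta_\gamma .
\end{equation}
\end{definition}

This is an affine function of $\mu$. It is weakly continuous, because the invariant probability measures on the blow-up form a compact set.

\begin{lemma}\label{lem-angle}
For every $\epsilon>0$ there is a smooth function $g$ on the blow-up, supported as close to the torus as we like, such that $\tilde\alpha=\alpha+dg$ satisfies $\tilde\alpha(\zeta)>0$ and $|\tilde\alpha(R)-\theta_\gamma|<\epsilon$ near the torus.
\end{lemma}

\begin{proof}
Let $\phi^\tau$ be the flow of $R$. Near the torus, $\frac1T\int_0^T(\phi^\tau)^*\alpha\,d\tau$ differs from $\alpha$ by an exact form $dg$. On the torus it is positive on $\zeta$, since $\phi^\tau$ permutes the circles of normal directions and preserves their orientation. Its value on $R$ is the time average of $\alpha(R)$. Take $T$ large and cut off $g$.
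\end{proof}

\subsection{Spinning tubes}

A \emph{profile} is a smooth non-increasing function $\chi:[0,\infty)\to[0,1]$ which has compact support and equals $1$ near $0$. Given a trajectory $y$, a profile, a small $r>0$ and a \emph{spin} $n\in\R$, define
\begin{equation}\label{eq-tube}
 \beta_y=\lambda_y-\chi(a_y/r^2)\,(\alpha_y-n\,dt).
\end{equation}
This form is smooth on $\R\times S^2$. By \eqref{eq-lambda},
\[
 \omega+d\beta_y=-d\big[\chi(a_y/r^2)\big]\wedge(\alpha_y-n\,dt).
\]
This two-form is supported within distance $O(r)$ of $y$, and has mass $1$ on each fiber. Its density and velocity are
\[
 \rho_y=-r^{-2}\chi'(a_y/r^2),\qquad V_y=\partial_t+W_y+n\zeta_y .
\]
Note that $V_y-R=O(|x-y|)$.

For $\mu\in\M$ put $\beta_\mu=\int\beta_y\,d\mu_t(y)$. All trajectories are given the same $r$ and the same spin, but finitely many closed orbits may be given a different profile from the rest. By invariance, $\beta_\mu$ is locally an integral over a fixed measure space of trajectories. It is therefore a smooth form on $Y$, and $\omega_{\beta_\mu}=\int(\omega+d\beta_y)\,d\mu_t(y)$.

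\subsection{Positivity of intersections}

The following picture in the plane explains the next lemma. As $r$ varies, a tube sweeps out the surfaces $(r,t)\mapsto(r,t,y(t)+re^{2\pi int}w)$, $w\in\mathbb{C}$. The surfaces with $w=0$ are the trivial cylinders over trajectories. Where two of these surfaces meet, the sign of the intersection is that of $n$ minus the angular velocity of $y'-y$. For large $n$ all intersections are positive.

\begin{lemma}\label{lem-positive}
There are $N,\delta>0$, depending only on $H$, with the following property. If $y,y'$ are within distance $\delta$ of $x$ and the spin is $\pm N$, then at $x$
\[
 |\alpha_y(R)|\le N,\qquad \pm(\eta_{y'}-\eta_y)(V_{y'}-V_y)\ge0 .
\]
\end{lemma}

\begin{proof}
The first quantity is bounded because $X(x)-W_y(x)=O(|x-y|)$. For the second,
\[
 V_{y'}-V_y=\pm2\pi N\,(y'-y)\times x+(W_{y'}-W_y),
\]
and the last term is at most $C|y'-y|$ with $C$ independent of $N$. By \eqref{eq-eta}, the restriction of $\eta_{y'}-\eta_y$ to the fiber is $\frac1{8\pi}\langle(y'-y)\times x,\cdot\,\rangle$, up to an error $O(\delta)|y'-y|$. For small $\delta$ we have $|(y'-y)\times x|\ge\frac12|y'-y|$. So the expression is at least $(cN-C')|y'-y|^2$ for some $c>0$. Take $N$ large.
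\end{proof}

Fix such an $N$, and note that $|\theta_\gamma|\le N$ for every $\gamma$. We write $\beta^\pm_{\mu,r}$ for the form $\beta_\mu$ with spin $\pm N$ and parameter $r$.

\begin{proposition}\label{prop-monotone}
Let $0<s<1$, and put $B^\pm_{\mu,r}=(1-s)H\,dt+s\beta^\pm_{\mu,r}$. As long as all tubes have radius less than $\delta$, the number $c_k(B^+_{\mu,r})$ is non-decreasing in $r$, and $c_k(B^-_{\mu,r})$ is non-increasing in $r$.
\end{proposition}

\begin{proof}
Write $B=B^\pm_{\mu,r}$ and $n=\pm N$. The form $\omega_B$ has density $D=1-s+s\int\rho_y\,d\mu_t>0$, and
\[
 D\,R_B=(1-s)R+s\int\rho_{y'}V_{y'}\,d\mu_t(y').
\]
By \eqref{eq-tube}, $\partial_r\beta_y=-\frac2r\rho_y\,a_y(\alpha_y-n\,dt)$, whatever the profile. The form $\alpha_y-n\,dt$ vanishes on $V_y$, so $a_y(\alpha_y-n\,dt)(V_{y'})=\eta_y(V_{y'}-V_y)$. Symmetrizing in $y$ and $y'$ gives
\begin{align*}
 \frac{rD}{2s}\,(\partial_rB)(R_B)={}&(1-s)\int\rho_y\,a_y\big(n-\alpha_y(R)\big)\,d\mu_t\\
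 &+\frac s2\iint\rho_y\,\rho_{y'}\,(\eta_{y'}-\eta_y)(V_{y'}-V_y)\,d\mu_t\,d\mu_t .
\end{align*}
By Lemma \ref{lem-positive}, both terms are non-negative for $n=N$ and non-positive for $n=-N$. Now apply Lemma \ref{lem-meanvalue} with $\kappa=0$.
\end{proof}

\section{Proof of the implied existence theorem}\label{sec-implied}

We prove Theorem \ref{thm-implied}. Put
\[
 \kappa=\inf_\gamma\big(\Lk(\gamma,\mu_1)-\Lk(\gamma,\mu_2)\big).
\]
We must show that $\kappa\le\int H\,d\mu_1-\int H\,d\mu_2$. This is trivial if $\mu_1=\mu_2$. Otherwise, removing their common part and rescaling, we may assume that $\mu_1$ and $\mu_2$ are mutually singular. We give the tubes of $\mu_1$ spin $N$ and those of $\mu_2$ spin $-N$. Fix $\epsilon>0$.

\subsection{The choice of profiles}

Fix one profile and call it \emph{standard}. On a tube with this profile we have $|V_y-R|\le C_0r$, where $C_0$ is independent of $r$. Near $y$,
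\[
 \beta_y=(\lambda_y-\alpha_y)+(1-\chi)\alpha_y+n\chi\,dt,
\]
and $1-\chi$ vanishes unless $|x-y|$ is at least a fixed multiple of $r$. Hence:

\begin{quote}
$(*)$ If $dt(U)=1$ and $|U-R|\le Cr$, then $|\beta_y(U)|$ is bounded in terms of $H$, $C$ and the profile alone.
\end{quote}

\noindent Let $C_1$ be this bound for the standard profile and $C=C_0$. Call a simple closed orbit $\gamma$ \emph{heavy} if $(\mu_1+\mu_2)(\gamma)>\epsilon/(C_1+N)$. There are finitely many heavy orbits, and each is charged by only one of the two measures. For each of them choose $g$ as in Lemma \ref{lem-angle}.

Give the heavy orbits a profile with $\chi=1$ on $[0,K]$ and $|z\chi'(z)|\le1/K$ for all $z$. Give all other trajectories the standard profile.

\begin{lemma}\label{lem-heavy}
For $K$ large, the following holds on a neighborhood of each heavy orbit $\gamma$ of $\mu_1$, for all small $r$. Let $y$ be the nearest strand of $\gamma$. Let $U$ be a convex combination of $V_y$ and of vectors within $C_0r$ of $R$, with $dt=1$ on all of them. Then
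\[
 \big(\beta_y+d((1-\chi)g)\big)(U)\ge\theta_\gamma-3\epsilon .
\]
For a heavy orbit of $\mu_2$, the left side is at most $\theta_\gamma+3\epsilon$.
\end{lemma}

\begin{proof}
The form on the left is
\[
 (\lambda_y-\alpha)+(1-\chi)\tilde\alpha+\chi N\,dt-g\,d\chi .
\]
Its first term contributes less than $\epsilon$ near $\gamma$, and $N\ge\theta_\gamma$. It remains to estimate $\tilde\alpha(U)$ and $d\chi(U)$ where $a\ge Kr^2$.

In this region, a vector tangent to the fiber and of length at most $C_0r$ contributes $O(K^{-1/2})$ to $\tilde\alpha$ and to $d\log a$. Also $d\log a(R)$ is bounded and $da(V_y)=0$. Therefore $g\,d\chi(U)=O(1/K)$. On the boundary torus $V_y-R=(N-\alpha(R))\zeta$, so $\tilde\alpha(V_y)\ge\tilde\alpha(R)$ there. Thus both $\tilde\alpha(V_y)$ and $\tilde\alpha(R)$ exceed $\theta_\gamma-\epsilon$ near $\gamma$, and $\tilde\alpha(U)\ge\theta_\gamma-\epsilon-O(K^{-1/2})$. This proves the first claim. The second follows by reversing the inequalities.
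\end{proof}

Fix such a $K$. The profiles are now fixed.

\subsection{Exchanging the two measures}

\begin{lemma}\label{lem-exchange}
Fix $s\in(0,1)$ and $k\ge1$. For all sufficiently small $r$,
\[
 c_k(B^+_{\mu_1,r})-c_k(B^-_{\mu_2,r})\ge sk(\kappa-4\epsilon).
\]
\end{lemma}

\begin{proof}
We apply Lemma \ref{lem-meanvalue} to the segment from $B^-_{\mu_2,r}$ to $B^+_{\mu_1,r}$. Suppose its hypothesis fails for a sequence $r_j\to0$. Then there are vector fields $U_j$ belonging to these segments, with closed orbits $\gamma_j$ of degree at most $k$, such that
\begin{equation}\label{eq-bad}
 \frac1{\deg\gamma_j}\int_{\gamma_j}\big(\beta^+_{\mu_1,r_j}-\beta^-_{\mu_2,r_j}\big)<\kappa-4\epsilon .
\end{equation}
At each point, $U_j$ is a convex combination of $R$ and the velocities of the tubes through that point. So $U_j=R+O(r_j)$, and a subsequence of the $\gamma_j$ converges to a cover of a simple closed orbit $\gamma$ of $R$. Let $p$ be the degree of $\gamma$.

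The left side of \eqref{eq-bad} is the average along $\gamma_j$ of $\int\beta_y(U_j)\,d(\mu_{1,t}-\mu_{2,t})(y)$. The integrand is uniformly bounded by $(*)$. At a given time let $x\in\gamma_t$ be the limit of the points of $\gamma_j$. For $y\ne x$ the integrand tends to $\ell_t(x,y)$. By dominated convergence, these $y$ contribute in the limit the first term of \eqref{eq-link}, for each of the two measures.

There remains the strand $y=x$, which has mass $\mu_i(\gamma)/p$. In place of $\theta_\gamma$, it contributes the average of $\beta_y(U_j)$ along $\gamma_j$. There are two cases.
\begin{itemize}
 \item If $\gamma$ is not heavy, then for large $j$ only standard tubes meet $\gamma_j$. The average is then at most $C_1$ in absolute value, and replacing it by $\theta_\gamma$ makes an error of at most $\epsilon$.
 \item If $\gamma$ is heavy, Lemma \ref{lem-heavy} applies to $U_j$ along $\gamma_j$, and the exact term integrates to zero. The average is at least $\theta_\gamma-3\epsilon$ if $\gamma$ is charged by $\mu_1$, and at most $\theta_\gamma+3\epsilon$ if it is charged by $\mu_2$.
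\end{itemize}
In both cases the lower limit of the left side of \eqref{eq-bad} is at least
\[
 \Lk(\gamma,\mu_1)-\Lk(\gamma,\mu_2)-3\epsilon\ge\kappa-3\epsilon ,
\]
which is a contradiction.
\end{proof}

\subsection{Conclusion of the proof}

How small $r$ must be in Lemma \ref{lem-exchange} depends on $k$. Proposition \ref{prop-monotone} removes this dependence: the left side of the inequality is non-decreasing in $r$, so the inequality holds whenever the tubes have radius less than $\delta$. We may therefore fix $r$ and let $k\to\infty$. By \eqref{eq-weyl},
\[
 E(B^+_{\mu_1,r})-E(B^-_{\mu_2,r})\ge s(\kappa-4\epsilon).
\]
Divide by $s$ and let $s\to0$. This gives
\begin{equation}\label{eq-first}
 \int_Y\big(\beta^+_{\mu_1,r}-\beta^-_{\mu_2,r}\big)\wedge\omega_{H\,dt}\ge\kappa-4\epsilon .
\end{equation}
By Stokes' theorem,
\[
 \int_Y\beta_\mu\wedge\omega_{H\,dt}=\int_Y\beta_\mu\wedge\omega+\int_YH\,dt\wedge\omega_{\beta_\mu}-\int_YH\,dt\wedge\omega .
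\]
The function $\beta_y(\partial_t)-n\chi(a_y/r^2)$ is odd under the half-turn of $S^2$ about $y$. So the first term on the right is $O(r^2)$. The second tends to $\int H\,d\mu$ as $r\to0$, and the third does not depend on $\mu$. Letting $r\to0$ in \eqref{eq-first} gives $\int H\,d\mu_1-\int H\,d\mu_2\ge\kappa-4\epsilon$. Since $\epsilon$ was arbitrary, Theorem \ref{thm-implied} follows. \qed

\section{Inflation along a link}\label{sec-inflation}

\subsection{The choice of the link}

\begin{proposition}\label{prop-weights}
For every $\epsilon>0$ there are distinct simple closed orbits $\gamma_1,\dots,\gamma_m$, weights $\nu_i>0$ with $\sum\nu_i=1$, and $c\in\R$, such that
\[
 \Big|\sum_i\nu_i\Lk(\gamma_i,\mu)-\int H\,d\mu-c\Big|\le\epsilon\qquad\text{for all }\mu\in\M .
\]
\end{proposition}

\begin{proof}
For a finite convex combination $\nu$ of simple closed orbits, put $f_\nu(\mu)=\sum\nu_i\Lk(\gamma_i,\mu)-\int H\,d\mu$. The function $f_\nu(\mu_1)-f_\nu(\mu_2)$ is affine in $\nu$. It is affine and continuous on the compact convex set $\M\times\M$. By the minimax theorem \cite{Fan} and Theorem \ref{thm-implied},
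\[
 \inf_\nu\max_{\mu_1,\mu_2}\big(f_\nu(\mu_1)-f_\nu(\mu_2)\big)
 =\max_{\mu_1,\mu_2}\inf_\nu\big(f_\nu(\mu_1)-f_\nu(\mu_2)\big)\le0 .
\]
So some $f_\nu$ has oscillation at most $\epsilon$.
\end{proof}

\subsection{Moving the area onto the link}

Let $L=\bigcup\gamma_i$. Apply Lemma \ref{lem-angle} to each $\gamma_i$, with functions $g_i$ of disjoint supports, and write $\theta_i=\theta_{\gamma_i}$. On a punctured neighborhood of $\gamma_i$ define a vector field $V$ by
\[
 dt(V)=1,\qquad da(V)=0,\qquad\tilde\alpha_i(V)=\theta_i .
\]
It is smooth on the blow-up, so $V-R\to0$ as we approach $L$. By a \emph{shell} we mean a set $\Sigma=\{a_0\le a\le a_1\}$ with $a_0>0$ inside this neighborhood of $L$.

\begin{proposition}\label{prop-inflate}
There are a shell $\Sigma$ and a smooth one-form $\beta^*$ on $Y$ such that
\begin{enumerate}
 \item $\omega_{\beta^*}$ is supported in $\Sigma$, where it has non-negative density and velocity $V$;
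 \item $|\beta^*(R)-H|\le5\epsilon$ on $Y$, and $|\beta^*(V)-H|\le5\epsilon$ on $\Sigma$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $w_i=\nu_i/\deg\gamma_i\le1$ and $\lambda=\sum_i(\nu_i\lambda_{\gamma_i}+w_i\,dg_i)$. Then $d\lambda=-\omega$ on $Y\setminus L$. Near $\gamma_i$ we have $\lambda=w_i\tilde\alpha_i+\sigma_i$, where $\sigma_i$ is smooth across $\gamma_i$.

By Lemma \ref{lem-angle} there is a smooth function $F$ on $Y$ which equals $w_i\theta_i+\sigma_i(R)$ near $\gamma_i$ and satisfies $|F-\lambda(R)|\le\epsilon$ on $Y\setminus L$. The integral of $\lambda(R)$ against an invariant lift of $\mu$ is $\sum\nu_i\Lk(\gamma_i,\mu)$. So $F-H-c$ has mean at most $2\epsilon$ in absolute value for every $\mu\in\M$. Its time average over a long enough interval is then everywhere less than $3\epsilon$ in absolute value. A function differs from its time average by a derivative along the flow. Hence there is a smooth function $G$ on $Y$ with
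\[
 |F-H-c+dG(R)|<3\epsilon .
\]

Let $\chi$ be a profile. For small $r$ put
\[
 \beta^*=\lambda-\sum_iw_i\,\chi(a/r^2)\,(\tilde\alpha_i-\theta_i\,dt)+dG-c\,dt ,
\]
where the $i$th summand is supported near $\gamma_i$. This form is smooth on $Y$, and
\[
 \omega_{\beta^*}=-\sum_iw_i\,d\big[\chi(a/r^2)\big]\wedge(\tilde\alpha_i-\theta_i\,dt).
\]
Since $\tilde\alpha_i(\zeta)>0$, this proves (1) for a shell of radius $O(r)$.

The cut-off term replaces $\tilde\alpha_i(R)$ by a number between $\tilde\alpha_i(R)$ and $\theta_i$. So $\beta^*(R)$ is within $\epsilon$ of $F+dG(R)-c$. On the shell,
\[
 \beta^*(V)=w_i\theta_i+(\sigma_i+dG)(V)-c=F+dG(R)-c+o(1)\qquad\text{as }r\to0 .
\]
This proves (2).
\end{proof}

\section{Models on the link complement}\label{sec-models}

Keep $L$, $\Sigma$, $V$ and $\beta^*$ as in Section \ref{sec-inflation}. The hypothesis on the entropy enters only now.

\subsection{An integrable model}

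\begin{lemma}\label{lem-model}
If $h_{\rm top}(\varphi_H)=0$, there is an admissible form $\beta'$ such that $R_{\beta'}=V$ on $\Sigma$ and the return map of $R_{\beta'}$ preserves a Morse function.
\end{lemma}

\begin{proof}
Let $P$ and $\Sigma_0$ be the intersections of $L$ and $\Sigma$ with the fiber $t=0$. Then $\Sigma_0$ is a union of annuli, one around each point of $P$. Give them coordinates $(a,\vartheta)$ with $d\vartheta=\tilde\alpha_i$. The flow of $V$ preserves $a$ and $\tilde\alpha_i$. So its return map permutes these annuli by rotations $\vartheta\mapsto\vartheta+\mathrm{const}$.

Extend $V|_\Sigma$ to a vector field $V'$ on $Y$ which is tangent to $L$ and has $dt(V')=1$. Let $\varphi'$ be its return map. Interpolating linearly between $R$ and $V'$ shows that $\varphi'$ is isotopic to $\varphi_H$ relative to $P$. A pseudo-Anosov component in this isotopy class would force positive entropy, so all its Nielsen--Thurston components are periodic (see \cite{Boyland} for this and for the normal form).

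It follows that $\varphi'$ is isotopic, relative to $\Sigma_0$, to a diffeomorphism $\psi$ with the following structure.
\begin{itemize}
 \item There is a $\psi$-invariant union of disjoint closed annuli containing $\Sigma_0$. In suitable coordinates, $\psi$ maps each annulus to the next by a twist $(z,\vartheta)\mapsto(z,\vartheta+f(z))$.
 \item On a neighborhood of the closure of the complement of the annuli, $\psi$ has finite order.
\end{itemize}
The twists on the two sides of $\Sigma_0$ are chosen so that the isotopy is relative to $\Sigma_0$. A reducing annulus whose ends are exchanged by an iterate is counted as two annuli with a piece of finite order between them.

The form $dz\wedge d\vartheta$ and the function $z$ are invariant on the annuli. Extend them to an area form and a function on $S^2$, and average over the iterates of $\psi$ where it has finite order. A generic invariant perturbation there makes the function Morse. Thus $\psi$ preserves a Morse function and an area form, which we scale to have total area $1$.

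Use the isotopy to change $V'$ outside $\Sigma$, so that its return map becomes $\psi$. Transporting the area form along this flow gives a closed two-form on $Y$ which is positive on the fibers and has the flow as its kernel. Its integral over a fiber is $1$, so it equals $\omega+d\beta'$ for some $\beta'$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-main} for the sphere}

For small $\tau>0$, consider the broken line of admissible forms
\begin{equation}\label{eq-path}
 H\,dt\ \longrightarrow\ (1-\tau)\beta^*+\tau H\,dt\ \longrightarrow\ (1-\tau)\beta^*+\tau\beta' .
\end{equation}
Let $H'$ be the final Hamiltonian given by Lemma \ref{lem-moser}.

Along the first segment, the vector field is $R$ outside $\Sigma$, and a convex combination of $R$ and $V$ on $\Sigma$. By Proposition \ref{prop-inflate}(2), the Hamiltonian changes by at most $5\epsilon$.

Along the second segment, the derivative of the path is $\tau(\beta'-H\,dt)$. The vector field is pointwise a convex combination of $R$ and $R_{\beta'}$, since $V=R_{\beta'}$ on $\Sigma$. So the Hamiltonian changes by at most $C\tau$, with $C$ independent of $\tau$. For small $\tau$ we get $\max|H-H'|<6\epsilon$.

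At the end of the path the vector field is exactly $R_{\beta'}$. So $\varphi_{H'}$ is smoothly conjugate to $\psi$, and it preserves a Morse function. \qed

\subsection{Proof of Theorem \ref{thm-main} for the disc}

Identify the open disc of area $1$ with $S^2\setminus\{q\}$. Then $H$ vanishes on $S^1\times O$ for some small open disc $O$ about $q$, and $R=\partial_t$ there. We make three adjustments to the construction.

First, we may assume that $S^1\times\{q\}$ is not part of $L$. Indeed, for $x,x'\in O$ the form $\lambda_x-\lambda_{x'}$ is exact outside $S^1\times O$, and all linking numbers among the orbits in $S^1\times O$ vanish. So $\Lk(S^1\times\{x\},\cdot)$ does not depend on $x\in O$. Shrink $O$ so that $S^1\times O$ misses $L$ and $\Sigma$.

Second, on $S^1\times O$ we have $d\beta^*=-\omega$. So $\beta^*=-\lambda_O+b\,dt+dj$, where $\lambda_O$ is a primitive of $\omega$ vanishing at $q$, $b$ is a constant and $j$ is a function. Averaging in $t$ gives $|b|\le5\epsilon$. Subtract $d(fj)$ from $\beta^*$, where $f:O\to[0,1]$ is a cut-off function equal to $1$ near $q$. The new value of $\beta^*(R)$ lies between the old one and $b$, so Proposition \ref{prop-inflate} still holds. Now $\beta^*=-\lambda_O+b\,dt$ near $S^1\times\{q\}$.

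Third, in Lemma \ref{lem-model} take $V'=\partial_t$ near $S^1\times\{q\}$. Use the normal form relative to $P\cup\{q\}$, keeping a small disc about $q$ fixed throughout, and take the invariant area form to be $\omega$ near $q$. After subtracting a closed form, $\beta'$ vanishes near $S^1\times\{q\}$.

With these choices, the diffeomorphisms of Lemma \ref{lem-moser} for the path \eqref{eq-path} fix $S^1\times\{q\}$, and $\partial_uH_u$ is constant near it. So $H'$ equals a constant near $S^1\times\{q\}$, of absolute value less than $6\epsilon$. Subtracting this constant gives a compactly supported Hamiltonian within $12\epsilon$ of $H$ whose time-one map is integrable. \qed

\end{document}
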